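\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Bord}{\mathfrak{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Adams' $\mu$-family, Seiberg--Witten moduli spaces\\
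and diffeomorphisms of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z$ be a closed simply connected smooth manifold. If its dimension is even
and different from four, the higher homotopy groups of $\Diff(Z)$ are finitely
generated. In dimension four, Auckly and Ruberman found for each $j$ a manifold
$Z$, depending on $j$, for which $\pi_j\Diff(Z)$ is not finitely generated.

We prove that a single $4$-manifold works in all degrees: for large odd $p$ and
$Z=p\,\CP\#(p+2)\CPb$, the kernel of
\[ \pi_j\Diff(Z)\longrightarrow\pi_j\Homeo(Z) \]
fails to be finitely generated for every $j\ge1$. The same classes give
infinitely generated subgroups in all higher homotopy groups of the space of
positive scalar curvature metrics on $Z$. Following Crowley and Schick, we
compose families over spheres of small dimension with Adams' $\mu$-family. The
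composites are detected by the $\alpha$-invariant of a parametrised
Seiberg--Witten moduli space.
\end{abstract}

\section{Introduction}

Let $Z$ be a closed simply connected smooth manifold, and let $\Diff(Z)$ and
$\Homeo(Z)$ be its groups of diffeomorphisms and homeomorphisms. If
$\dim Z\ge6$ is even, then $\pi_j\Diff(Z)$ is finitely generated for all
$j\ge1$, by work of Kupers \cite{Ku} and Bustamante, Krannich and Kupers
\cite{BKK}.

Gauge theory shows that dimension four is different. Ruberman \cite{R1,R2} found
$4$-manifolds whose Torelli groups are not finitely generated. Baraglia
\cite{Ba} proved that $\pi_1\Diff(K3)$ is not finitely generated, and Lin
\cite{Li} gave many further examples in degree one. Auckly and Ruberman
\cite{AR} then constructed, for each $j$, simply connected $4$-manifolds $Z$ for
which the group
\[ K_j(Z):=\ker\bigl(\pi_j\Diff(Z)\to\pi_j\Homeo(Z)\bigr) \]
has a free summand of infinite rank. See \cite{Ko} for a survey.

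The manifolds of \cite{AR} grow with $j$, and each of them is treated in
finitely many degrees only. Watanabe's classes for $S^4$ \cite{Wa} occur in
infinitely many degrees, but they span a finite-dimensional space in each. This
leaves the question whether finite generation can fail in infinitely many
degrees for one simply connected manifold. Our first result says that it can
fail in all of them. We write $(\Z/2)^\infty$ for a countably infinite direct
sum.

\begin{theorem}\label{thm:1}
Let $p$ be a sufficiently large odd integer and let $Z=p\,\CP\#(p+2)\CPb$. Then
for every $j\ge1$ the group $K_j(Z)$, and hence $\pi_j\Diff(Z)$, is not finitely
generated. For $j\ge3$ it contains $(\Z/2)^\infty$.
\end{theorem}

After stabilisation, every simply connected $4$-manifold behaves in this way in
at least half of all degrees.

\begin{theorem}\label{thm:2}
Let $X$ be a closed oriented simply connected smooth $4$-manifold. For all
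sufficiently large $r$ the manifold $Z=X\#r(\CP\#\CPb)$ has the following
property. If $j\ge3$ and one of $j-b^+(Z)$, $j-b^-(Z)$ is congruent to $1$ or
$2$ modulo $4$, then $K_j(Z)$ contains $(\Z/2)^\infty$. In particular this holds
for all $j\ge3$ if the signature of $X$ is $2$ modulo $4$.
\end{theorem}

The idea comes from the paper \cite{CS} of Crowley and Schick. They obtain
elements of $\pi_*\Diff(D^7,\partial)$ in infinitely many degrees by composing
one class with Adams' elements $\mu_{8i+1}$. This is possible because all the
$\mu_{8i+1}$ live on $S^5$, and the composites are non-zero because the
$\alpha$-invariant is multiplicative.

We compose in the same way a bundle of $4$-manifolds over $S^k$, whose
Seiberg--Witten invariant is odd, with a map $\gamma\colon S^m\to S^k$. The
parametrised moduli space of the new bundle consists of an odd number of fibres
of $\gamma$. Under a parity condition it has a canonical spin structure, and its
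$\alpha$-invariant is that of $\gamma$. In \cite{CS}, Morlet's delooping provides
a sphere large enough to carry the $\mu$-family. Here we construct the required
bundles over $S^k$, $k\le12$, directly. The parity condition allows only half of
all degrees, and we reach the other half by reversing the orientation of $Z$.

\subsection{Positive scalar curvature}

Let $\cR^+(Z)$ be the space of metrics of positive scalar curvature on $Z$.
Hitchin \cite{H} studied it through the orbit map
$T\colon\Diff(Z)\to\cR^+(Z)$, $h\mapsto h^*g$. For spin manifolds of dimension
at least six, $T_*$ is non-zero in infinitely many degrees \cite{CS,CSS}. In
dimension four, Ruberman \cite{R3} found manifolds for which $\cR^+(Z)$ has
infinitely many components, and \cite{AR} gives infinite generation in any
prescribed degree. Kang, Park and Taniguchi \cite{KPT} have recently shown that
$\cR^+(S^4)$ has non-zero homotopy groups in infinitely many degrees.

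The manifolds in our theorems are connected sums of copies of $\CP$ and $\CPb$,
so they carry metrics of positive Ricci curvature \cite{SY}.

\begin{corollary}\label{cor:1}
Let $Z$ and $j$ be as in Theorem \ref{thm:1} or Theorem \ref{thm:2}. Let $\cR$
be the space of metrics of positive scalar curvature, or of positive Ricci
curvature, on $Z$. For every $g\in\cR$ the image of
\[ T_*\colon\pi_j\Diff(Z)\longrightarrow\pi_j(\cR,g) \]
is not finitely generated. For $j\ge3$ it contains $(\Z/2)^\infty$.
\end{corollary}

We know of no earlier example of a closed simply connected manifold for which
$\Diff(Z)$ or $\cR^+(Z)$ has infinitely generated homotopy groups in infinitely
many degrees.

\section{Compositions and Seiberg--Witten moduli spaces}

Section \ref{subsec:families} fixes our conventions for families of
Seiberg--Witten equations. Section \ref{subsec:alpha} defines the
$\alpha$-invariant of a family and computes it on compositions. Sections
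\ref{subsec:nucleus} and \ref{subsec:spheres} construct the bundles over spheres
to which we apply this computation, and Section \ref{subsec:dissolve} arranges
that they all have the same fibre. The theorems are proved in Section
\ref{subsec:proof} and the corollary in Section \ref{subsec:psc}. Throughout,
$Q:=S^2\times S^2$, and $\Bord_*$ denotes unoriented bordism.

\subsection{Families of Seiberg--Witten equations}\label{subsec:families}

Let $Z$ be a closed oriented simply connected $4$-manifold of signature
$\sigma$. Fix a ball $B\subset Z$ and let $\cD$ be the group of diffeomorphisms
which are the identity on $B$. Spin$^c$ structures on $Z$ correspond to
characteristic classes $c\in H^2(Z;\Z)$. We put
\[ a(c):=\frac{c^2-\sigma}{8},\qquad d(c):=2a(c)-1-b^+(Z). \]
These are the complex index of the Dirac operator and the expected dimension of
the moduli space. \emph{We always assume that $c^2>0$.} Let $\cD_c\subset\cD$ be
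the stabiliser of $c$.

Let $P$ be a compact manifold and $W\to P$ a smooth $Z$-bundle with structure
group $\cD_c$. Since $H^0(Z,B)=H^1(Z,B)=0$, every component of the space of
spin$^c$ structures on $Z$ which are standard on $B$ is weakly contractible.
Hence $W$ has an essentially unique fibrewise spin$^c$ structure which is a
product on $P\times B$ and has class $c$ on the fibres. Let $\ind D\in K(P)$ be
the index of the corresponding family of Dirac operators.

By a \emph{parameter} we mean a fibrewise metric together with a fibrewise
self-dual $2$-form $\omega$ whose $L^2$-norm on each fibre is less than $1$. The
space of parameters is contractible. The equations
\[ D_A\psi=0,\qquad F_A^+=q(\psi)+i\omega \]
have no reducible solution on any fibre, because such a solution would give
$\|\omega\|_{L^2}\ge2\pi\|c^+\|\ge2\pi\sqrt{c^2}$. So there are no walls,
however large $\dim P$ is.

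We use the standard compactness and transversality theory for families
\cite{LL,BK}. For generic $\omega$ the parameter is regular, and the solutions
modulo gauge on all fibres form a compact manifold $\cM$ of dimension
$\dim P+d(c)$. A regular parameter over $\partial P$ extends to one over $P$.
For $k=-d(c)$, counting points therefore defines a homomorphism
\[ \SW_c\colon\Bord_k(B\cD_c)\longrightarrow\Z/2 . \]
If $b^+(Z)>k+1$ this is the usual mod $2$ invariant of families. For $k\ge2$ we
also regard it as a homomorphism on $\pi_k(B\cD_c)=\pi_k(B\cD)$.

\subsection{The $\alpha$-invariant}\label{subsec:alpha}

For a single manifold, spin structures on the moduli space were studied by
Sasahira \cite{Sa}. The resulting invariant is a shadow of the one of Bauer and
Furuta \cite{BF}. We need the version for families.

Let $\cC\to P$ be the bundle of irreducible configurations modulo gauge. The
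linearised equations and the gauge fixing condition form a family of real
Fredholm operators over $\cC$. Its index is a virtual bundle $\Xi$, that is, a
map $\cC\to\Z\times BO$. For a regular parameter there is a canonical stable
isomorphism
\begin{equation}\label{eq:tangent}
 T\cM\cong(TP\oplus\Xi)|_{\cM}.
\end{equation}

\begin{lemma}\label{lem:spin}
Suppose that $P$ is simply connected, that $a(c)$ is even, and that
$c_1(\ind D)$ vanishes modulo $2$. Then $\Xi$ is orientable, and for each
orientation it has a unique spin structure.
\end{lemma}

\begin{proof}
Divide only by the gauge transformations which are trivial at the centre of $B$.
This gives a circle bundle over $\cC$. Since $b_1(Z)=0$, its total space is
weakly equivalent to $P$. If $L$ is the associated line bundle, we obtain a weak
equivalence $\cC\to P\times\mathbb{CP}^\infty$. In particular $\cC$ is simply
connected, which gives orientability and uniqueness.

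Scaling the zeroth order terms to zero deforms the linearisation to
$D_A\oplus(d^*+d^+)$. The circle acts by scalars on spinors and trivially on
forms. Hence, replacing $L$ by its dual if necessary,
\[ \Xi=(\ind D\otimes L)_\R-H^+-\underline{\R}, \]
where $H^+\to P$ is the bundle of self-dual harmonic forms. This bundle is
trivial: the local system $H^2(Z;\R)$ is trivial, and the space of its maximal
positive subspaces is contractible. Therefore
$w_2(\Xi)=c_1(\ind D)+a(c)\,c_1(L)=0$ modulo $2$.
\end{proof}

Let $a(c)$ be even, let $m\ge3$, and suppose that $n:=m+d(c)$ is positive and
congruent to $1$ or $2$ modulo $8$. An element $\phi\in\pi_m(B\cD)$ is a bundle
over $S^m$. For a regular parameter, Lemma \ref{lem:spin} and
\eqref{eq:tangent} make $\cM$ a closed spin $n$-manifold. We define
\[ A_c(\phi):=\alpha(\cM)\in KO_n\cong\Z/2 , \]
where $\alpha\colon\Omega^{\rm spin}_*\to KO_*$ is the index of the real Dirac
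operator. The orientation of $\Xi$ affects only the sign, and so does not
matter.

\begin{proposition}\label{prop:properties}
The map $A_c\colon\pi_m(B\cD)\to\Z/2$ is a well-defined homomorphism. Let $I_c$
denote either $A_c$ or, for $m=-d(c)\ge2$, the homomorphism $\SW_c$. Then for
$\phi\in\pi_m(B\cD)$ the following hold.
\begin{enumerate}
\item[(i)] $I_c(h\cdot\phi)=I_{h^*c}(\phi)$ for $h\in\cD$.
\item[(ii)] $I_c(\phi)=0$ if the bundle $\phi$ has a fibrewise metric of
positive scalar curvature.
\item[(iii)] Among the classes $c$ of a given square, only finitely many have
$I_c(\phi)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ be $S^m\times[0,1]$, or $S^{m+1}$ with three discs removed. Then $P$ is
spin and simply connected, and $H^2(P;\Z/2)=0$. By Lemma \ref{lem:spin}, the
moduli space over $P$ is a spin bordism between the moduli spaces over the
boundary spheres. The first choice of $P$ shows that $A_c$ is well defined, and
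the second that it is additive. Part (i) holds because the action of $h$ only
changes the identification of the base fibre with $Z$.

For (ii) and (iii), choose a fibrewise metric and take $\omega=0$. If there is
no solution on any fibre, then this parameter is regular and $I_c(\phi)=0$. By
the Weitzenb\"ock formula a solution satisfies
$|\psi|^2\le\max(0,-\min{\rm scal})$, with the usual normalisation of $q$. There
are no reducible solutions, so (ii) follows. In general the estimate bounds
$\|c^+\|$ independently of $c$ and of the fibre. If $c^2$ is fixed, it also
bounds $\|c^+\|^2+\|c^-\|^2=2\|c^+\|^2-c^2$. As $S^m$ is compact, this leaves
finitely many $c$.
\end{proof}

For $\gamma\in\pi_m(S^k)$ let $\alpha(\gamma)\in KO_{m-k}$ be the
$\alpha$-invariant of a regular fibre of $\gamma$ with its Pontryagin framing.
The next formula takes the place of the commutative diagram in
\cite[Section 2.4]{CS}.

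\begin{proposition}\label{prop:composition}
Let $a(c)$ be even, let $k=-d(c)\ge2$ and let $\phi\in\pi_k(B\cD)$. If $k=2$,
assume that $c_1(\ind D)$ is even for the bundle $\phi$. Then for
$\gamma\in\pi_m(S^k)$ with $m>k$ and $m-k\equiv1,2\pmod8$ we have
\[ A_c(\phi\circ\gamma)=\SW_c(\phi)\cdot\alpha(\gamma). \]
\end{proposition}

\begin{proof}
Choose a regular parameter for $\phi$. The moduli space consists of points
$x_1,\dots,x_s\in\cC$, lying over $y_1,\dots,y_s\in S^k$, and
$s\equiv\SW_c(\phi)$ modulo $2$. Regularity means that at $x_i$ the fibrewise
linearisation is injective, and that differentiation along the base identifies
$T_{y_i}S^k$ with its cokernel.

Represent $\gamma$ by a smooth map for which all $y_i$ are regular values. Then
the pulled back parameter is regular, and its moduli space is
\[ \cM'=\coprod_{i=1}^s\gamma^{-1}(y_i). \]
The bundle $\Xi'$ of the new family is the pull-back of $\Xi$ along the natural
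map $\cC'\to\cC$. Lemma \ref{lem:spin} applies to both families, so the spin
structure of $\Xi'$ is pulled back from that of $\Xi$.

The map $\cC'\to\cC$ sends the $i$th piece of $\cM'$ to the single point $x_i$.
On that piece $\Xi'$ is therefore the constant bundle $-T_{y_i}S^k$ with its
constant spin structure. Moreover \eqref{eq:tangent} is the isomorphism defined
by $d\gamma$. So, up to orientation, the piece has the spin structure of the
Pontryagin framing, and it contributes $\alpha(\gamma)$.
\end{proof}

We now recall the elements with which we compose.

\begin{lemma}\label{lem:mu}
Let $\eps\in\{1,2\}$ and $i\ge0$. Suppose that $k\ge5$, or that $i=0$ and
$k\ge2$. Then there is $\gamma\in\pi_{k+8i+\eps}(S^k)$ with
$\alpha(\gamma)\ne0$. It can be chosen of order two, except when
$(k,i,\eps)=(2,0,1)$.
\end{lemma}

\begin{proof}
For $i=0$ take the Hopf map $\eta$ or $\eta^2$. For $i\ge1$, Adams \cite{A}
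constructed $\mu_{8i+1}\in\pi^S_{8i+1}$ with $\alpha(\mu_{8i+1})\ne0$ and
$\alpha(\eta\mu_{8i+1})\ne0$. By \cite[Section 2.3]{CS} one can choose
$\mu_{8i+1}$ to be the stabilisation of an element of order two in
$\pi_{8i+6}(S^5)$; compare also Curtis \cite{Cu}. Suspend this element to $S^k$
and, if $\eps=2$, precompose it with $\eta$.
\end{proof}

\subsection{A diffeomorphism of the stabilised nucleus}\label{subsec:nucleus}

We use two theorems of Wall.
\begin{itemize}
\item Closed simply connected $4$-manifolds with isomorphic intersection forms
become diffeomorphic after summing with sufficiently many copies of $Q$
\cite{W2}.
\item If $V$ is simply connected with indefinite intersection form, then every
automorphism of the form of $V\#Q$ is induced by a diffeomorphism \cite{W1}.
Here $V$ may be closed or bounded by a homology sphere. In the second case the
diffeomorphism is the identity near the boundary, since Wall's diffeomorphisms
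are supported in the interior.
\end{itemize}

\begin{lemma}\label{lem:handles}
Let $V$ and $V'$ be compact simply connected non-spin $4$-manifolds. Suppose
that they are related by a cobordism relative to the boundary which consists of
$r$ handles of index $2$ followed by $r'$ handles of index $3$. Then
$V\#rQ\cong V'\#r'Q$ relative to the boundary.
\end{lemma}

\begin{proof}
The middle level arises from $V$ by surgery on $r$ circles, and from $V'$ by
surgery on $r'$ circles. In a simply connected non-spin $4$-manifold, surgery on
a circle with either framing is connected sum with $Q$ \cite[Section 5.2]{GS}.
\end{proof}

Let $N$ be Gompf's nucleus of the $K3$ surface \cite{G1}, a regular
neighbourhood of a cusp fibre and a section. It is simply connected and its
boundary is a homology sphere. The group $H_2(N)$ is generated by two tori of
square zero, namely the fibre and the smoothed union of a fibre and the section.
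Let $N'$ be obtained by a logarithmic transformation of multiplicity $3$ on a
regular fibre. It is again simply connected, and $\partial N'=\partial N$. Put
\[ C:=N\#\CPb,\qquad C':=N'\#\CPb,\qquad R:=C\#Q . \]

\begin{lemma}\label{lem:psi}
There is a diffeomorphism $\Psi\colon R\to C'\#Q$, equal to the identity near
the boundary, which maps $H_2(C)$ to $H_2(C')$ and is the identity on $H_2(Q)$.
\end{lemma}

\begin{proof}
The first step is the round handle argument of Baykur and Sunukjian \cite{BS}.
The logarithmic transformation is the product of a circle with an integral Dehn
surgery on the core of a solid torus. Its trace is the product of a circle with
a $2$-handle, and so consists of one $2$-handle and one $3$-handle. Lemma
\ref{lem:handles} gives a diffeomorphism $R\to C'\#Q$ relative to the boundary.

The forms of $C$ and $C'$ are odd and unimodular with $b^+=1$ and $b^-=2$, so
they are isomorphic. By Wall's second theorem we can correct the diffeomorphism
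so that it induces the sum of such an isomorphism and the identity.
\end{proof}

An embedded sphere $\Delta$ of square $2$ has a tubular neighbourhood $TS^2$,
and thus a Dehn twist $\rho_\Delta$ supported near it. The twist acts on
homology as the reflection in $[\Delta]$. Its isotopy class depends only on the
isotopy class of $\Delta$.

Let $\Delta_0\subset R$ be the diagonal of the summand $Q$, and let $\Delta_1$
be the preimage under $\Psi$ of the diagonal in $C'\#Q$. Let $\rho_0$ be the
twist in $\Delta_0$, and let $\rho_1$ be the conjugate by $\Psi$ of the same
twist in $C'\#Q$. It is a twist in $\Delta_1$. We define
\[ f:=\rho_1\rho_0^{-1}\in\Diff(R,\partial). \]
Diffeomorphisms of this kind go back to Ruberman \cite{R1}, and their stable
isotopies to \cite{AKMR}.

\begin{lemma}\label{lem:f}
The diffeomorphism $f$ acts trivially on homology. Relative to the boundary, it
is topologically isotopic to the identity in $R$, and smoothly isotopic to the
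identity in $R\#Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:psi} the spheres $\Delta_0$ and $\Delta_1$ are homologous,
which gives the first claim. The second follows from a theorem of Orson and
Powell \cite{OP}. For a compact simply connected $4$-manifold bounded by a
homology sphere, it says that a homeomorphism which fixes the boundary and acts
trivially on $H_2$ is isotopic to the identity relative to the boundary.

For the third claim we use the theorem of Auckly, Kim, Melvin, Ruberman and
Schwartz \cite{AKMRS}. It concerns two homologous spheres with simply connected
complements in a simply connected $4$-manifold. If their class is not
characteristic, they become isotopic after one sum with $Q$, taken away from the
spheres. The complement of the diagonal in $Q$ is homotopy equivalent to $S^2$.
The diagonal is not characteristic, as it meets $S^2\times\{{\rm pt}\}$ once.
So $\Delta_0$ and $\Delta_1$ are isotopic in $R\#Q$, and hence so are $\rho_0$
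and $\rho_1$.
\end{proof}

\subsection{Families over spheres}\label{subsec:spheres}

Commuting diffeomorphisms $h_1,\dots,h_k\in\cD_c$ define a bundle over the torus
$T^k$. We write $[h_1,\dots,h_k]\in\Bord_k(B\cD_c)$ for its class. The following
special case of the gluing formula of Baraglia and Konno is also the basis of
\cite{KL}.

\begin{theorem}[\cite{BK}]\label{thm:gluing}
Let $M$ be closed and simply connected with $b^+(M)>k+1$, and let $c\in H^2(M)$
be characteristic with expected dimension zero. Let $h_1,\dots,h_k$ be the twists
in the diagonals of the $k$ summands $Q$ of $M\#kQ$. Then
\[ \SW_c[h_1,\dots,h_k]=\SW(M,c)\pmod2 . \]
\end{theorem}

Indeed, their formula multiplies $\SW(M,c)$ by $\langle w_k(H^+),[T^k]\rangle$
for the family with fibre $kQ$. This number is $1$, since $H^+$ is the sum of the
M\"obius bundles of the $k$ circles.

Auckly and Ruberman \cite{AR} produce families over spheres by taking
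commutators with stable isotopies. The next proof is a variant of their idea. We
use $k$ disjoint copies of $f$, so that only the isotopy of Lemma \ref{lem:f} is
needed.

\begin{proposition}\label{prop:spheres}
Let $k\ge2$, and let $M^\flat$ be a closed simply connected symplectic
$4$-manifold containing $k$ disjoint copies of $N$. Let $M$ be obtained by
blowing up one point in each copy. Write $b^+(M)=2a-1$, and assume that
$2a-1>k+1$ and $8a+\sigma(M)>0$. Put $Z:=M\#kQ$.

Then there are a characteristic class $c\in H^2(M)\subset H^2(Z)$ with $c^2>0$,
$a(c)=a$ and $d(c)=-k$, and an element $\phi\in\pi_k(B\cD)$, such that
\begin{enumerate}
\item[(i)] $\SW_c(\phi)=1$;
\item[(ii)] $\phi$ maps to zero in $\pi_k(B\Homeo(Z))$;
\item[(iii)] if $k=2$, then $c_1(\ind D)$ is even for the bundle $\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The manifold $M$ contains disjoint copies $C_1,\dots,C_k$ of $C$. Let $M^\circ$
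be their complement and choose $B\subset M^\circ$. We attach the $i$th summand
$Q$ inside $C_i$, so that $Z$ contains disjoint copies $R_1,\dots,R_k$ of $R$.
Let $\rho_{i,0}$, $\rho_{i,1}$ and $f_i$ be the copies of $\rho_0$, $\rho_1$ and
$f$ supported in $R_i$.

\smallskip\noindent\emph{Step 1: the family over the torus.}
For $\delta\in\{0,1\}^k$ let $M_\delta$ be obtained from $M$ by replacing $C_i$
with $C'$ whenever $\delta_i=1$. Applying $\Psi$ on these $R_i$ gives a
diffeomorphism $Z\cong M_\delta\#kQ$. It carries
$\rho_{1,\delta_1},\dots,\rho_{k,\delta_k}$ to the twists in the diagonals. We
use it to identify $H^2(M_\delta)$ with
\[ H^2(M)=H^2(M^\circ)\oplus H^2(C_1)\oplus\dots\oplus H^2(C_k). \]

Write the mod $2$ Seiberg--Witten invariants of a manifold $V$ as the element
$\mathcal S(V)=\sum_c\SW(V,c)\,t^c$ of the group ring $\F_2[H^2(V)]$. By Taubes
\cite{T1,T2}, the element $\Phi:=\mathcal S(M^\flat)$ is non-zero and $M^\flat$
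has simple type. By the adjunction inequality, basic classes vanish on tori of
square zero, and hence on each $H_2(N)$. Thus $\Phi\in\F_2[H^2(M^\circ)]$.

Blowing up multiplies $\mathcal S$ by $t^e+t^{-e}$, where $e$ is the exceptional
class. A logarithmic transformation of multiplicity $3$ in a cusp neighbourhood
multiplies it by $t^{2u}+1+t^{-2u}$, where $u\ne0$ is dual to the multiple
fibre. Both operations preserve simple type; see \cite{FS} and \cite{GS}. Hence
\[ \mathcal S(M_\delta)=\Phi\cdot\prod_{i=1}^k\lambda_{i,\delta_i}, \]
where $\lambda_{i,0},\lambda_{i,1}\in\F_2[H^2(C_i)]$ are sums of two and of six
distinct monomials respectively. In particular $\lambda_{i,0}\ne\lambda_{i,1}$.
The group ring is an integral domain, so
\[ \sum_\delta\mathcal S(M_\delta)
   =\Phi\cdot\prod_{i=1}^k(\lambda_{i,0}+\lambda_{i,1})\ne0 . \]
Choose $c$ with non-zero coefficient in this sum. It is a basic class of some
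$M_\delta$, so its expected dimension there is zero. This gives $a(c)=a$ and
$c^2=8a+\sigma(M)>0$, and on $Z$ we have $d(c)=-k$.

All the twists preserve $c$. They define a homomorphism from a product of $k$
free groups of rank two to $\cD_c$. In $\Bord_1$ of the classifying space of the
$i$th free group we have $[f_i]=[\rho_{i,0}]+[\rho_{i,1}]$. Taking products and
applying Theorem \ref{thm:gluing}, we find
\begin{equation}\label{eq:torus}
 \SW_c[f_1,\dots,f_k]
 =\sum_\delta\SW_c[\rho_{1,\delta_1},\dots,\rho_{k,\delta_k}]
 =\sum_\delta\SW(M_\delta,c)=1 .
\end{equation}

\smallskip\noindent\emph{Step 2: from the torus to the sphere.}
Put $U_1:=R_1$. Let $U_{l+1}$ be the union of $U_l$, $R_{l+1}$ and a thickened
arc joining them, chosen to avoid $B$ and the remaining $R_i$. Let
$G_l\subset\cD_c$ be the group of diffeomorphisms supported in $U_l$ which act
trivially on $H^2(Z)$. Let $H_l$ be the group of homeomorphisms supported in
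$U_l$. We construct by induction maps $\phi_l\colon S^l\to BG_l$ such that
\[ [\phi_l]=[f_1,\dots,f_l]\in\Bord_l(BG_l)
   \quad\text{and}\quad \phi_l\text{ is null-homotopic in }BH_l . \]
For $l=1$ we take the loop given by $f_1$ and use Lemma \ref{lem:f}.

Suppose that $\phi_l$ is given. Since $f_{l+1}$ commutes with $G_l$, there is a
homomorphism $G_l\times\Z\to G_{l+1}$. Together with $\phi_l$ it gives a map
\[ F\colon S^l\times S^1\longrightarrow BG_{l+1}
   \quad\text{with}\quad[F]=[f_1,\dots,f_{l+1}]. \]
The region $U_{l+1}$ contains a boundary connected sum of $R_{l+1}$ with the
punctured summand $Q$ of $R_1$. This is a copy of $R_{l+1}\#Q$. By Lemma
\ref{lem:f}, $f_{l+1}$ lies in the identity component of $G_{l+1}$. Therefore
$F$ extends over
\[ Y_l:=(S^l\times S^1)\cup_{\{*\}\times S^1}D^2
   \;\simeq\;S^l\wedge S^1_+\;\simeq\;S^l\vee S^{l+1}. \]
Let $\phi_{l+1}$ be the restriction of the extension to $S^{l+1}$. The maps
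$S^l\times S^1\to Y_l$ and $S^{l+1}\to Y_l$ both represent the non-zero element
of $\widetilde\Bord_{l+1}(Y_l)\cong\Z/2$. So $[\phi_{l+1}]=[F]$.

The group $H_l$ also commutes with $f_{l+1}$, and $\phi_l$ is null-homotopic in
$BH_l$. Hence the map $Y_l\to BH_{l+1}$ extends over
$(D^{l+1}\times S^1)\cup D^2$. This space is contractible, so $\phi_{l+1}$ is
null-homotopic in $BH_{l+1}$. The induction is complete.

Put $\phi:=\phi_k$. Then (ii) holds, and (i) follows from \eqref{eq:torus}.

\smallskip\noindent\emph{Step 3: the index bundle for $k=2$.}
The parity of $\langle c_1(\ind D),[P]\rangle$ is a bordism invariant of
families over surfaces $P$. So we may compute it for the family $W\to T^2$ given
by $f_1$ and $f_2$. By the index theorem for families, this number is the
integral over $W$ of a characteristic form of degree six of the fibrewise
spin$^c$ structure.

The complement of $R_i$ is connected and has $H^1=0$. Hence $f_i$ lifts to an
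automorphism of the spin$^c$ structure which is the identity outside $R_i$. We
can thus choose connections which are pulled back from $Z$ outside
$R_1\cup R_2$, and from the mapping torus of $f_i$ over $R_i$. The form is then
locally pulled back from manifolds of dimension at most five, so it vanishes.
This proves (iii).
\end{proof}

\subsection{A common fibre}\label{subsec:dissolve}

We shall apply Proposition \ref{prop:spheres} for several $k$ and for both
orientations of one manifold. This requires symplectic manifolds of arbitrary
signature which become standard after a sum with $Q$. The method below is that
of Mandelbaum and Gompf \cite{G2}; Braungardt and Kotschick \cite{BrK} prove
closely related statements. We give the proof because we also need the nuclei.

Call a manifold \emph{standard} if it is a connected sum of copies of $\CP$ and
$\CPb$. Recall that $\CPb\#Q\cong\CP\#2\CPb$.

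\begin{proposition}\label{prop:dissolve}
Fix $k\ge2$ and $\sigma\in\Z$. For all sufficiently large $a$ there is a
manifold $M$ as in Proposition \ref{prop:spheres}, with $b^+(M)=2a-1$ and
signature $\sigma$, such that $M\#kQ$ is standard.
\end{proposition}

\begin{proof}
There is a closed simply connected symplectic $4$-manifold $Y$ of signature
$s>0$ which contains a symplectic torus of square zero with simply connected
complement \cite{AP}; see also \cite{St}. Write $b^+(Y)=2y-1$.

The $K3$ surface contains three disjoint copies of $N$, one of which contains a
fibre \cite{GM}. For $n\ge k+2$ the elliptic surface $E(n)$ is a fibre sum with
at least $k/2$ summands $K3$ and one further summand. So it contains $k$ disjoint
copies of $N$ which miss a neighbourhood of a regular fibre.

Write $a=ly+n$ with $k+2\le n\le k+1+y$. Form the symplectic sum \cite{G3} of
$E(n)$ with $l$ copies of $Y$, along $l$ fibres in that neighbourhood. The result
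is simply connected, with $b^+=2a-1$ and signature $ls-8n$. Blow it up
$b:=ls-8n-\sigma$ times. For large $a$ we have $b\ge k$, and we put exactly one
of the points in each of the $k$ nuclei. The resulting manifold $M$ satisfies the
hypotheses of Proposition \ref{prop:spheres} when $a$ is large.

Let $V_i$ be the sum of $V_0:=E(n)\#b\,\CPb$ with the first $i$ copies of $Y$,
so that $V_l=M$. Each $V_i$ is simply connected and non-spin. Attaching
$T^2\times[-1,1]\times D^2$ gives a cobordism from $V_{i-1}\sqcup Y$ to $V_i$. It
has one $1$-handle, two $2$-handles and one $3$-handle, and the level after the
$1$-handle is $V_{i-1}\#Y$. Lemma \ref{lem:handles} gives
$V_i\#Q\cong V_{i-1}\#Y\#2Q$. By induction,
\begin{equation}\label{eq:split}
 M\#Q\cong E(n)\#\,l\,Y\#\,b\,\CPb\#(l+1)Q .
\end{equation}

By Wall's first theorem there is $r$ such that $V\#\CPb\#rQ$ is standard when
$V$ is $Y$ or one of the finitely many $E(n)$ in question. This standard manifold
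has $b^+\ge r$ and $b^-\ge r+1$. So it is itself the sum of $\CPb\#rQ$ and a
standard manifold. If $l+1\ge r$, we can therefore replace the summands $E(n)$
and $Y$ in \eqref{eq:split} by standard ones, one after the other. Hence $M\#Q$
is standard for large $a$, and so is $M\#kQ$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{subsec:proof}

We first pass from one non-zero class to infinitely many. The argument is the
one which Baraglia \cite{Ba} uses for the $K3$ surface.

\begin{lemma}\label{lem:orbit}
Let $Z$ and $c$ be as in Proposition \ref{prop:spheres}, and let $I_c$ be as in
Proposition \ref{prop:properties}. Suppose that $\xi\in\pi_m(B\cD)$ has
$I_c(\xi)=1$. Let $\Lambda$ be the subgroup generated by the elements
$h\cdot\xi$, $h\in\cD$, and let $\mathcal O$ be the $\cD$-orbit of $c$. Then
\[ I:=(I_{c'})_{c'\in\mathcal O}\colon\pi_m(B\cD)\longrightarrow
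   \bigoplus_{\mathcal O}\Z/2 \]
is defined and $I(\Lambda)$ is infinite.
\end{lemma}

\begin{proof}
The map takes values in the direct sum by Proposition
\ref{prop:properties}(iii). By part (i), each coordinate of $I$ is non-zero on
$\Lambda$. So it suffices to show that $\mathcal O$ is infinite.

Choose $v\in H^2(M)$ of even square with $c\cdot v\ne0$, and a non-zero isotropic
class $w$ in one summand $Q$. The Eichler transformation
\[ x\longmapsto x+(x\cdot w)v-(x\cdot v)w-\tfrac12v^2(x\cdot w)w \]
is an isometry, and its $n$th power sends $c$ to $c-n(c\cdot v)w$. By Wall's
second theorem it is induced by a diffeomorphism, which we can isotope into
$\cD$.
\end{proof}

Both theorems follow from the next statement.

\begin{proposition}\label{prop:main}
Fix $\sigma\in\Z$. For all sufficiently large $p$, the manifold
$Z=p\,\CP\#(p-\sigma)\CPb$ has the following properties.
\begin{enumerate}
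\item[(i)] If $j\ge3$ and $j-p\equiv1,2\pmod4$, then $K_j(Z)$ contains
$(\Z/2)^\infty$.
\item[(ii)] If $p\equiv1\pmod4$, then $K_1(Z)$ and $K_2(Z)$ are not finitely
generated.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the integers $k$ with
\[ 2\le k\le12,\qquad k\equiv p+1\pmod4 . \]
For each of them $a:=(p-k+1)/2$ is an even integer. There are finitely many such
$k$. So for large $p$, Proposition \ref{prop:dissolve} provides for each of them a
manifold $M$ with $M\#kQ\cong Z$. Proposition \ref{prop:spheres} then gives a
class $c$ with $a(c)$ even, and $\phi\in\pi_k(B\cD)$ with $\SW_c(\phi)=1$.

Let $j$ be as in (i), and let $\eps\in\{1,2\}$ satisfy $j-p\equiv\eps\pmod4$.
Then $j+1-\eps$ is at least $2$ and congruent to $p+1$ modulo $4$. We can
therefore write
\[ j+1=k+8i+\eps \]
with $k$ as above and $i\ge0$, in such a way that $k\ge5$ if $i>0$. Take
$\gamma\in\pi_{j+1}(S^k)$ from Lemma \ref{lem:mu}, and put
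\[ \xi:=\phi\circ\gamma\in\pi_{j+1}(B\cD). \]
Proposition \ref{prop:composition} gives $A_c(\xi)=1$. As $j\ge3$, we can take
$\gamma$ of order two, and then $2\xi=0$.

In case (ii) the value $k=2$ is available. For $j=1$ put $\xi:=\phi$, so that
$\SW_c(\xi)=1$. For $j=2$ put $\xi:=\phi\circ\eta$. Then $A_c(\xi)=1$ by
Proposition \ref{prop:composition} and Proposition \ref{prop:spheres}(iii).

In every case Lemma \ref{lem:orbit} shows that the subgroup
$\Lambda\subset\pi_{j+1}(B\cD)=\pi_j(\cD)$ is not finitely generated. In case (i)
it is an infinite $\F_2$-vector space. By Proposition \ref{prop:spheres}(ii), it
maps to zero in $\pi_j\Homeo(Z)$.

It remains to forget the ball. Restriction to $B$ gives a fibration of
$\Diff^+(Z)$ with fibre $\cD$, whose base is homotopy equivalent to the oriented
frame bundle of $Z$. The frame bundle is a finite complex with finite fundamental
group, so its homotopy groups are finitely generated. Hence the kernel of
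$\pi_j(\cD)\to\pi_j\Diff(Z)$ is finitely generated. The image of $\Lambda$ is
thus a subgroup of $K_j(Z)$ which is not finitely generated. In case (i) it is
isomorphic to $(\Z/2)^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Wall's first theorem, $Z$ is standard for large $r$, and its signature is
$\sigma(X)$. The group $K_j(Z)$ does not depend on the orientation. So we can
apply Proposition \ref{prop:main}(i) to $Z$, with $p=b^+(Z)$, and to $-Z$, with
$p=b^-(Z)$. If $\sigma(X)\equiv2\pmod4$, the two conditions on $j$ together cover
all residues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
For $j\ge3$, apply Proposition \ref{prop:main}(i) to both orientations as above.
One of $p$ and $p+2$ is congruent to $1$ modulo $4$. For the corresponding
orientation, Proposition \ref{prop:main}(ii) covers $j=1$ and $j=2$.
\end{proof}

\begin{remark}
The lower bound for $p$ is not explicit, because it involves the number $r$ in
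the proof of Proposition \ref{prop:dissolve}. We make no claim about
$\pi_0\Diff(Z)$.
\end{remark}

\begin{remark}
The classes used above for $j\ge3$ are torsion. We do not know whether
$\pi_j\Diff(Z)\otimes\mathbb{Q}$ can be infinite-dimensional for infinitely many
$j$ when $Z$ is simply connected.
\end{remark}

\subsection{Positive scalar curvature metrics: Corollary \ref{cor:1}}
\label{subsec:psc}

Orient $Z$ as in the proof above for the given $j$, and let
$\Lambda\subset\pi_j(\cD)$ and $I$ be as there. Suppose that $\zeta\in\Lambda$
satisfies $T_*\zeta=0$ in $\pi_j(\cR,g)$. The bundle over $S^{j+1}$ defined by
$\zeta$ is obtained by gluing two copies of $D^{j+1}\times Z$. Put the constant
metric $g$ on the first copy. On the boundary of the second copy it becomes a
family of metrics representing $\pm T_*\zeta$. By assumption this family extends
over the disc within $\cR$.

The bundle therefore has a fibrewise metric of positive scalar curvature, and
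$I(\zeta)=0$ by Proposition \ref{prop:properties}(ii). So $I|_\Lambda$ factors
through $T_*(\Lambda)$. By Lemma \ref{lem:orbit}, $T_*(\Lambda)$ maps onto an
infinite $\F_2$-vector space, and for $j\ge3$ it is itself an $\F_2$-vector
space. It is a subgroup of the abelian group $T_*(\pi_j\Diff(Z))$, and Corollary
\ref{cor:1} follows. \qed

\appendix
\section{The classes of Theorem \ref{thm:1}: table of degrees}

Six families over spheres suffice for Theorem \ref{thm:1}. For each $j$, the
table lists the residue of $b^+$ for the orientation of $Z$ which is used, the
sphere $S^k$ carrying the family $\phi$, and the stable class of the map with
which $\phi$ is composed. Here $i\ge0$ and $\mu_1:=\eta$.

\medskip
\begin{center}
\begin{tabular}{|l|c|c|l|}
\hline
degree $j$ & $b^+\bmod4$ & $k$ & composed with\\ \hline
$1$, \ $2$, \ $3$ & $1$ & $2$ & $\id$, \ $\eta$, \ $\eta^2$\\ \hline
$4$, \ $5$ & $3$ & $4$ & $\eta$, \ $\eta^2$\\ \hline
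$8i+6$, \ $8i+7$ & $1$ & $6$ & $\mu_{8i+1}$, \ $\eta\mu_{8i+1}$\\ \hline
$8i+8$, \ $8i+9$ & $3$ & $8$ & $\mu_{8i+1}$, \ $\eta\mu_{8i+1}$\\ \hline
$8i+10$, \ $8i+11$ & $1$ & $10$ & $\mu_{8i+1}$, \ $\eta\mu_{8i+1}$\\ \hline
$8i+12$, \ $8i+13$ & $3$ & $12$ & $\mu_{8i+1}$, \ $\eta\mu_{8i+1}$\\ \hline
\end{tabular}
\end{center}

\end{document}
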